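# Log-epiperimetric inequalities for harmonic maps: rough traces and cylindrical singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caniato and Parise proved a symmetric log-epiperimetric inequality for maps into an analytic manifold, at cones with smooth link and for traces $C^{2,\alpha}$-close to the link. We prove it for all traces of bounded energy that are merely $L^2$-close. We also prove it at cones with singular link, namely cylinders over strictly minimizing, nonresonant cones. No integrability is assumed, and the singular set may have gaps. Uniqueness of the tangent map follows at every point where such a cylinder occurs, and at infinity.

## 1. Introduction

Let $N\subset\mathbb R^L$ be a closed real-analytic submanifold. "Minimizing" means locally minimizing for $D(u;\Omega)=\int_\Omega|\nabla u|^2$ among maps into $N$. Let $B$ be the unit ball and $D(u)=D(u;B)$. For a map $c$ on a unit sphere, $E(c)$ is its Dirichlet energy and $\tilde c$ is its $0$-homogeneous extension.

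Write $\mathbb R^n=\mathbb R^m\times\mathbb R^k$ with $m\ge3$ and $k\ge0$. Put $X=(x,y)$, $r=|x|$, $\omega=x/r$ and $\Sigma=\{x=0\}$. Fix a smooth harmonic map $\varphi:S^{m-1}\to N$ and set
$$\Phi(x,y)=\varphi(x/|x|),\qquad \mathcal E(u)=D(u)-D(\Phi).$$
We also regard $\Phi$ as a map on $\mathbb R^m$. The Łojasiewicz–Simon inequality ([S83], [S96, §3.14]) gives $\theta\in(0,\frac12]$ such that
$$|E(\psi)-E(\varphi)|^{1-\theta}\le C\|\tau(\psi)\|_{L^2}\tag{1.1}$$
for $\psi$ near $\varphi$ in $C^3$, where $\tau$ is the tension field. If $\varphi$ is integrable, one can take $\theta=\frac12$. Put $\gamma=1-2\theta\in[0,1)$.

### Previous results

For $k=0$, Simon [S83] proved that a tangent map $\Phi$ is unique. Caniato and Parise [CP], following [EnSV, EdSV], proved inequality (1.2) below for $k=0$ and traces $C^{2,\alpha}$-close to $\varphi$. They also deduced uniqueness at infinity. Analyticity cannot be dropped [W].

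At non-isolated singularities, the general uniqueness statements for tangent maps or their axes hold only almost everywhere [S95, NV]. Under topological hypotheses, part of the top stratum is a Hölder manifold [HL, M].

Uniqueness at a given cylindrical point is the subject of Simon's method [S93, S94]; see [H] for harmonic maps. It requires an **integrable** cross-section. It also requires either the absence of gaps in the singular set or, for hypersurfaces, strict stability and strict minimality with further conditions on Jacobi fields. Székelyhidi [Sz] and Firester–Tsiamis–Wang [FTW] treated two quadratic minimal cones whose cylinders carry extra Jacobi fields. The lack of a Łojasiewicz inequality at singular links is pointed out in [Sz]. Particular cylindrical Alt–Phillips cones are treated by epiperimetric inequalities in [CT].

### New results

**Definition.** A nonconstant $\varphi$ is *strictly minimizing* if $\Phi$ is minimizing on $\mathbb R^m$ and there is $\sigma\in(0,\frac{m-2}2)$ with the following property. Every minimizing $U:\mathbb R^m\to N$ with
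$$D(U;B_s)=O(s^{m-2}),\qquad \|U-\Phi\|_{L^2(B_s)}=O(s^{m/2-\sigma})\qquad(s\to\infty)$$
is a translate of $\Phi$.

We call $\varphi$ *nonresonant* if, for each integer $1\le d<\frac{m-2}2$, every Jacobi field of $\Phi$ on $\mathbb R^m\setminus\{0\}$ that is homogeneous of degree $-d$ has the form $\partial_e\Phi$.

The first condition is modelled on the Hardt–Simon characterization of strictly minimizing hypercones by decay rates [HS]. The second is vacuous for $m=3,4$, and in particular on the top stratum $m=3$. Both concern only the cross-section.

**Theorem 1.** *Assume that $k=0$, or that $\varphi$ is strictly minimizing and nonresonant. For each $\Lambda$ there are $\delta,\varepsilon>0$ such that every $c\in W^{1,2}(S^{n-1},N)$ with*
$$E(c)\le\Lambda,\qquad\|c-\Phi\|_{L^2(S^{n-1})}<\delta$$
*has an extension $w\in W^{1,2}(B,N)$ satisfying*
$$\mathcal E(w)\le\mathcal E(\tilde c)-\varepsilon|\mathcal E(\tilde c)|^{1+\gamma}.\tag{1.2}$$

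**Theorem 2.** *Let $\varphi$ be as in Theorem 1.*

*(a) If a minimizing map $u$ has $\Phi$ as a tangent map at $0$, then $\Phi$ is its only tangent map there. As $\rho\to0$,*
$$\|u(\rho\,\cdot)-\Phi\|_{L^2(S^{n-1})}\le\begin{cases}C|\log\rho|^{-\theta/\gamma},&\gamma>0,\\ Ce^{-c|\log\rho|},&\gamma=0.\end{cases}$$

*(b) The same holds as $\rho\to\infty$ if $u:\mathbb R^n\to N$ is minimizing and has $\Phi$ as a tangent map at infinity.*

*(c) In (a), if $k\geq1$, the points near $0$ of density at least $D(\Phi)$ lie on a $k$-dimensional $C^1$ submanifold.*

For $k=0$, Theorem 1 contains the main theorem of [CP] and replaces $C^{2,\alpha}$ by $L^2$. For $k\ge1$ it is, to my knowledge, the first epiperimetric inequality for manifold-valued maps at a singular link. Theorem 2 appears to be the first pointwise uniqueness theorem for cylindrical tangent maps with non-integrable cross-section. Arbitrary singular links are not covered.

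Section 9 shows the following.

- Every $N$ with $\pi_2(N)\ne0$ carries tangent maps satisfying the hypotheses.
- For $N=\mathbb{CP}^\ell$, Theorem 2 applies at every point of the top stratum.
- There are non-integrable examples, and examples with no topological obstruction.
- For strictly minimizing $\varphi$, the exponent in (1.2) is dictated by the Łojasiewicz inequality on the cross-section.

The competitor minimizes the energy with the radial derivative counted twice. This is an elliptic substitute for the flows used in [CSV, CP]. For $k\geq 1$, the main step is to show that its distance from a cylinder over an *approximately* harmonic map is bounded linearly by its radial derivative (Proposition 7). The blow-up scheme and the use of stationarity for translation modes follow ideas of [S93]. The reduction of the energy to slices follows an idea of [S95].

## 2. Preliminaries

We use the following standard facts [SU1, SU2, Lu, S96].

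**(F1)** Let $A_j\to A$ smoothly be positive definite coefficient matrices. Let $w_j$ minimize $\int A_j^{ab}\partial_aw\cdot\partial_bw$, with locally bounded energies. Then $\rho^{2-n}D(w_j;B_\rho(X))$ is locally uniformly bounded. A subsequence converges to a minimizer, strongly in $W^{1,2}_{\rm loc}$ and smoothly on compact subsets of the regular set of the limit. (Since $n\ge3$, these functionals are Dirichlet energies of Riemannian metrics.)

**(F2)** Suppose minimizers on a ball have boundary values bounded in $C^{2,\alpha}$ and converge strongly in $W^{1,2}$ to a map that is smooth near the boundary. Then they are eventually bounded in $C^{2,\alpha}$ near the boundary. We fix $\alpha=\frac12$.

**(F3)** A minimizer on $\mathbb R^n$ that is independent of $y$ is minimizing on $\mathbb R^m$.

**Jacobi fields.** Let $L=-D\tau_\varphi$ be the Jacobi operator on $S^{m-1}$, and let $\langle\cdot,\cdot\rangle$ be the $L^2(S^{m-1})$ product. The Jacobi operator of $\Phi$ is
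$$\mathcal Lv=v_{rr}+\tfrac{m-1}rv_r+\Delta_yv-r^{-2}Lv .$$
If $Lf=\lambda f$, the $f$-component of a $y$-independent Jacobi field is a combination of $r^{\mu^+}$ and $r^{\mu^-}$, with a logarithm if the exponents coincide. Here
$$\mu^\pm=-\tfrac{m-2}2\pm\sqrt{\tfrac{(m-2)^2}4+\lambda}.$$
Call $\beta$ *non-indicial* if $-\beta$ is not the real part of any such root. Increasing $\sigma$ slightly, we assume that $\sigma$ is non-indicial.

Let $\varphi$ be nonconstant. For $e\in\mathbb R^m$ write $\partial_e\Phi=r^{-1}f_e(\omega)$. The space $\mathcal T=\{f_e\}$ consists of eigenfunctions with roots $-1$ and $3-m$. The map $e\mapsto f_e$ is injective, since otherwise $\Phi$ would be invariant along a line of $\mathbb R^m$ and hence continuous at $0$.

For $\psi:S^{m-1}\to N$ put $\Psi(x,y)=\psi(x/|x|)$ and $\Psi^\zeta(x,y)=\Psi(x-\zeta,y)$. For $\psi$ near $\varphi$ in $C^2$,
$$c\min\Big\{1,\frac{|\zeta-\zeta'|}\rho\Big\}\le\rho^{-m/2}\|\Psi^\zeta-\Psi^{\zeta'}\|_{L^2(B^m_\rho(\zeta))}\le C\frac{|\zeta-\zeta'|}\rho.\tag{2.1}$$
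The upper bound holds on every ball of radius $\rho$, because $|\nabla\Psi|\le C/r$. For the lower bound, scale to $\rho=1$. Small displacements are handled by the injectivity of $e\mapsto f_e$, and intermediate ones by compactness. For large displacements, $\Psi^{\zeta'}$ is almost constant on the ball.

**The modified energy.** Put $\nu=X/|X|$ and
$$R(w)=\|\partial_\nu w\|_{L^2(B)},\qquad J(w)=D(w)+R(w)^2.$$
The coefficient matrix $A=I+\nu\otimes\nu$ of $J$ is smooth on $\dot B=B\setminus\{0\}$. With $\mathrm{II}$ the suitably signed second fundamental form of $N$, the Euler–Lagrange equation is
$$\mathcal N(w):=\operatorname{div}(A\nabla w)+A^{ab}\,\mathrm{II}_w(\partial_aw,\partial_bw)=0.$$
It is invariant under rotations and dilations. For a $J$-minimizer and $Y\in C_c^\infty(\dot B,\mathbb R^n)$, inner variation gives
$$\int|\nabla w|^2\operatorname{div}Y-2\,\partial_aw\cdot\partial_bw\,\partial_aY^b=\int2\,\partial_\nu w\cdot\partial_{[\nu,Y]}w-|\partial_\nu w|^2\operatorname{div}Y.\tag{2.2}$$
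This also holds for $Y=g(|X|)X$ with $g$ constant near $0$, since its flow preserves rays. For such fields it reads
$$\int\big((n-2)g+|X|g'\big)\big(|\nabla w|^2+|\partial_\nu w|^2\big)=4\int|X|g'|\partial_\nu w|^2 .$$
Hence $\frac d{d\rho}\big(\rho^{2-n}J(w;B_\rho)\big)=4\rho^{2-n}\int_{\partial B_\rho}|\partial_\nu w|^2$. It follows that $D(w;B_\rho)=\rho^{n-2}D(w)+O(R(w)^2)$ for $\rho\ge\frac13$.

Fix a smooth $\eta_0=\eta_0(|X|)$ supported in $\{\frac13<|X|<\frac23\}$, with $-\int\eta_0'(\rho)\rho^{n-2}d\rho=1$. Then
$$\mathcal E(w)=\int\eta_0\big(|\nabla w|^2-|\nabla\Phi|^2\big)+O(R(w)^2).\tag{2.3}$$

## 3. The competitor

Theorem 1 reduces to the following Łojasiewicz inequality.

**Proposition 3.** *Let $\varphi$ be as in Theorem 1. Let $w_j$ be $J$-minimizers on $B$ with bounded energies, $w_j\to\Phi$ in $L^2(B)$ and $R(w_j)\to0$. Then $|\mathcal E(w_j)|^{1+\gamma}\le CR(w_j)^2$ for all large $j$.*

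Here and below, constants may depend on the sequence but not on $j$.

**Proof of Theorem 1.** Suppose the theorem fails. Then there are $c_j\to\Phi$ in $L^2$, with $E(c_j)\le\Lambda$, for which no extension satisfies (1.2) with $\varepsilon=1/j$. Let $w_j$ minimize $J$ with trace $c_j$, and put $G_j=D(\tilde c_j)-D(w_j)$. Since $J(w_j)\le J(\tilde c_j)=D(\tilde c_j)$,
$$R(w_j)^2\le G_j<\tfrac1j|\mathcal E(\tilde c_j)|^{1+\gamma}\longrightarrow0 .$$
The map $w_j-\tilde c_j$ has zero trace, so $\|w_j-\tilde c_j\|_{L^2}\le CR(w_j)$. Thus $w_j\to\Phi$ in $L^2$, and Proposition 3 gives
$$|\mathcal E(\tilde c_j)|^{1+\gamma}\le CG_j^{1+\gamma}+C|\mathcal E(w_j)|^{1+\gamma}\le CG_j .$$
This is a contradiction for large $j$. ∎

**Proof of Proposition 3 for $k=0$.** By (F1), $w_j\to\Phi$ smoothly on compact subsets of $\dot B$. By dilation invariance, $X\cdot\nabla w_j$ solves the linearization of $\mathcal N=0$ at $w_j$. Its $C^1$ norm on $\operatorname{supp}\eta_0$ is therefore $O(R(w_j))$. In polar coordinates the equation gives
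$$\tau(w_j(r\,\cdot))=-2r^2\big(\partial_r^2w_j+\tfrac{n-1}r\partial_rw_j\big)^\top=O(R(w_j)).$$
Apply (1.1) on each sphere and use (2.3). This gives $|\mathcal E(w_j)|\le CR(w_j)^{1/(1-\theta)}$, and $2(1-\theta)=1+\gamma$. ∎

In Sections 4–7, $\varphi$ is strictly minimizing and, unless stated otherwise, $k\ge1$. Nonresonance is used only in Section 7.

## 4. An estimate near the axis

Define
$$b(\psi)=\int_{S^{m-1}}|\nabla\psi|^2\omega,\qquad t(\psi)=\|\tau(\psi)\|_{C^{0,\alpha}}+|b(\psi)|,$$
$$H(w,\psi)=\|w-\Psi\|_{L^2(B)}+t(\psi)+R(w).$$
The function $t$ is locally Lipschitz on $C^{2,\alpha}$. Also $t(\varphi)=0$, because $\Phi$ is stationary.

Call a sequence $(w_j,\psi_j)$ *admissible* if the $w_j$ are $J$-minimizers with bounded energies, $\psi_j\to\varphi$ in $C^{2,\alpha}$, and $H_j:=H(w_j,\psi_j)\to0$.

Since $\partial_\nu\Psi=0$ and $X\cdot\nabla\Psi^\zeta=\zeta\cdot\nabla_x\Psi^\zeta$, we have
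$$\mathcal N(\Psi)=r^{-2}\tau(\psi),\qquad|\mathcal N(\Psi^\zeta)|\le C\,\frac{t(\psi)+|\zeta|}{|x-\zeta|^2}\quad\big(\tfrac1{10}\le|X|\le1,\ |\zeta|\le1\big).\tag{4.1}$$

For an admissible sequence, $w_j\to\Phi$ smoothly off $\Sigma$. There $w_j-\Psi_j$ solves a linear elliptic system with right side $-r^{-2}\tau(\psi_j)$. The map $\Psi_j$ is independent of $r$ and $y$, so this system can be differentiated in $r$ and $y$ without losing $C^{0,\alpha}$ control of its data. For compact $K\subset B\setminus\Sigma$ and large $j$, Schauder estimates give
$$\|w_j-\Psi_j\|_{C^{2,\alpha}(K)}+\|\partial_rw_j\|_{C^{2,\alpha}(K)}+\|\nabla_yw_j\|_{C^{2,\alpha}(K)}\le C_KH_j.\tag{4.2}$$

Fix $\rho_0=\frac1{10}$ and a non-indicial $\beta\in[\sigma,\frac m2)$. Note that $\beta\neq1$. For $\frac14\le|y|\le\frac34$, $|\zeta|\le\rho_0$ and $0<\rho\le\rho_0$, put
$$e_j(\zeta,y,\rho)^2=\rho^{-n}\int_{B^m_\rho(\zeta)\times B^k_\rho(y)}|w_j-\Psi_j^\zeta|^2,$$
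$$T_j(y)^2=\sup_{\rho\le\rho_0}\rho^{2\beta+2-n}\int_{B^m_{2\rho_0}\times B^k_\rho(y)}|\nabla_yw_j|^2 .$$

**Lemma 4.** *Let $(w_j,\psi_j)$ be admissible. For all large $j$ and every such $y$, there is $\zeta$ with*
$$|\zeta|+\sup_{\rho\le\rho_0}\rho^\beta e_j(\zeta,y,\rho)\le C\,(H_j+T_j(y)),$$
*where $C$ is independent of $j$ and $y$. The same holds for $D$-minimizers on $B^m$, with $k=0$, $T_j=0$, and $R$ omitted from $H$.*

**Proof.** Let $M_j$ be the minimum of the continuous function $\zeta\mapsto\sup_\rho\rho^\beta e_j(\zeta,y,\rho)$. We minimize over $|\zeta|\le\rho_0$ if $\beta<1$, and allow only $\zeta=0$ if $\beta>1$. Let $\zeta_j$ attain the minimum. Since $e_j(0,y,\rho)\le\min\{C,\rho^{-n/2}H_j\}$, we have $M_j\to0$ uniformly in $y$.

By (2.1), $\min\{1,|\zeta_j|/\rho\}\le C(\rho^{-\beta}M_j+\rho^{-n/2}H_j)$. So for each fixed $\rho$ and large $j$,
$$|\zeta_j|\le C\rho^{1-\beta}M_j+C_\rho H_j.\tag{4.3}$$
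It therefore suffices to show $M_j\le C(H_j+T_j(y))$.

Suppose instead that $H_j+T_j(y_j)=o(M_j)$ along a subsequence, for some points $y_j$. We drop $y_j$ from the notation. Then $|\zeta_j|=o(M_j)$: this is trivial if $\beta>1$, and follows from (4.3) with $\rho$ arbitrarily small if $\beta<1$.

Let $\rho_j$ be the **largest** $\rho\le\rho_0$ with $\rho^\beta e_j(\zeta_j,\rho)\ge M_j/2$. The bound
$$e_j(\zeta,\rho)\le\rho^{-n/2}H_j+C|\zeta|/\rho\tag{4.4}$$
shows that $\rho_j\to0$. Put $h_j=\rho_j^{-\beta}M_j$, which is bounded because $e_j$ is. Put $\hat w_j(X)=w_j((\zeta_j,y_j)+\rho_jX)$ and $Z_s=B^m_s\times B^k_s$. For each $s>0$ and large $j$,
$$\|\hat w_j-\Psi_j\|_{L^2(Z_s)}\le h_js^{n/2-\beta},\qquad\|\hat w_j-\Psi_j\|_{L^2(Z_1)}\ge\frac{h_j}2,\qquad\|\nabla_y\hat w_j\|_{L^2(Z_s)}=o(h_j).\tag{4.5}$$

Along a subsequence, the rescaled coefficients converge to a constant matrix that differs from $I$ only in the $y$-block. By (F1), $\hat w_j$ subconverges to a minimizer $U$ for that matrix, and $U$ is independent of $y$. After a linear change of $y$, (F3) shows that $U$ is minimizing on $\mathbb R^m$. Its energy growth is $O(s^{m-2})$ by (F1). Strict minimality and (4.5) now give $U=\Phi^a$ for some $a\in\mathbb R^m$. Passing to a subsequence, there are two cases.

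*Case 1: $h_j\to0$.* Then $U=\Phi$. The error in (4.1) is $o(h_j)r^{-2}$ after rescaling, since $h_j\ge M_j$. So $v_j=(\hat w_j-\Psi_j)/h_j$ subconverges in $C^1_{\rm loc}(\mathbb R^n\setminus\Sigma)$ to a $y$-independent Jacobi field $v$. It satisfies $\|v\|_{L^2(B^m_s)}\le Cs^{m/2-\beta}$ for all $s>0$. As $\beta$ is non-indicial, every eigencomponent of $v$ vanishes.

On the other hand, for $s<1$ the Poincaré inequality in $y$ gives
$$\int_{B_s^m\times B_1^k}|v_j|^2\le Cs^{-k}\int_{Z_s}|v_j|^2+C_s\int_{Z_1}|\nabla_yv_j|^2\le Cs^{m-2\beta}+o(1).$$
Thus $v_j\to0$ in $L^2(Z_1)$, contradicting (4.5).

*Case 2: $h_j\to h>0$.* Then $M_j\asymp\rho_j^\beta$, and $a\ne0$ by (4.5). Comparing (2.1) with (4.5) for large $s$ forces $\beta<1$. We show that $\zeta_j'=\zeta_j+\rho_ja$ is a better centre. Fix a large $K$, and put $\rho'=\rho+\rho_j|a|$.

- If $\rho\le\rho_j/K$, then $\rho^\beta e_j(\zeta_j',\rho)\le CK^{-\beta}M_j$.
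- If $\rho_j/K\le\rho\le K\rho_j$, then $\rho^\beta e_j(\zeta'_j,\rho)=o(M_j)$, since $\hat w_j\to\Phi^a$.
- If $\rho\ge K\rho_j$ and $\rho'\le\rho_0$, then $e_j(\zeta_j',\rho)\le(\rho'/\rho)^{n/2}e_j(\zeta_j,\rho')+C\rho_j/\rho$ by (2.1). Maximality of $\rho_j$ gives
$$\rho^\beta e_j(\zeta_j',\rho)\le\tfrac12(1+|a|/K)^{n/2}M_j+CK^{\beta-1}M_j.$$
- If $\rho'>\rho_0$, then $e_j(\zeta_j',\rho)=o(M_j)$ by (4.4), since $\rho_j=o(M_j)$.

Taking $K$ large and then $j$ large, we get $\sup_\rho\rho^\beta e_j(\zeta_j',\rho)\le\frac34M_j$. This contradicts the definition of $M_j$. ∎

## 5. A reverse inequality on the cross-section

**Lemma 5.** *(a) If $\psi$ is sufficiently close to $\varphi$ in $C^{2,\alpha}$, then every $U\in W^{1,2}(B^m,N)$ with trace $\psi$ satisfies*
$$(m-2)D(U)\ge E(\psi)-C\,t(\psi)^2 .$$
*(b) For every eigenfunction $f\perp\mathcal T$ of $L$, the root $\mu^+$ is real and $\mu^+>-\sigma$.*

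**Proof.** Let $\psi_j\to\varphi$ in $C^{2,\alpha}$, and let $U_j$ minimize $D$ with trace $\psi_j$. We have $D(U_j)\le D(\Psi_j)\to D(\Phi)$. So any weak limit is a strong limit and is a minimizer with trace $\varphi$. Extended by $\Phi$, it is minimizing on $\mathbb R^m$, and it equals $\Phi$ by strict minimality. Hence $U_j\to\Phi$ in $W^{1,2}$.

Put $H_j=\|U_j-\Psi_j\|_{L^2}+t(\psi_j)$. By (F1), (F2) and Schauder estimates, $U_j-\Psi_j=O(H_j)$ in $C^{2,\alpha}(\overline{B^m}\setminus B_s^m)$ for each $s>0$. Stationarity under dilations and translations gives
$$(m-2)D(U_j)=E(\psi_j)-\int_{\partial B^m}|\partial_rU_j|^2,\tag{5.1}$$
$$e\cdot b(\psi_j)=2\int_{\partial B^m}\partial_eU_j\cdot\partial_rU_j+O(H_j^2).\tag{5.2}$$
We claim that $H_j\le Ct(\psi_j)$ for large $j$. As the sequence was arbitrary, this and (5.1) prove (a).

Suppose $t(\psi_j)=o(H_j)$ along a subsequence. Then $(U_j-\Psi_j)/H_j$ subconverges away from $0$ to a Jacobi field $v$ vanishing on $\partial B^m$. Apply Lemma 4 with $\beta=\sigma$, and let $a=\lim\zeta_j/H_j$. Together with (2.1), the lemma shows that the convergence is strong in $L^2(B^m)$, so $\|v\|_{L^2}=1$. It also gives
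$$\|v+\partial_a\Phi\|_{L^2(B_\rho^m)}\le C\rho^{m/2-\sigma}.\tag{5.3}$$

Since $\operatorname{Re}\mu^-\le-\frac{m-2}2<-\sigma$, the Jacobi field $v+\partial_a\Phi$ contains only modes $r^{\mu^+}$ with $\mu^+>-\sigma$. Its boundary value is $f_a$. Hence
$$v=\big(r^{\max\{-1,\,3-m\}}-r^{-1}\big)f_a .$$
For $m\ge4$ this vanishes. For $m=3$, divide (5.2) by $H_j$ and take $e=a$. In the limit $\langle f_a,f_a\rangle=0$, so again $v=0$. This contradiction proves the claim.

For (b), let $\psi_j$ be the nearest-point projection of $\varphi+f/j$ to $N$. Then $H_j\le Ct(\psi_j)\le C/j$. As above, $j(U_j-\Psi_j)$ subconverges to some $v$ satisfying (5.3). The limit $v+f$ of $j(U_j-\Phi)$ is a Jacobi field with boundary value $f$. Since $f\perp\mathcal T$, its $f$-component is nonzero and has $L^2(B_\rho^m)$ norm $O(\rho^{m/2-\sigma})$. Thus $\operatorname{Re}\mu^+>-\sigma>-\frac{m-2}2$, which also forces $\mu^+$ to be real. ∎

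## 6. The tilt estimate

**Lemma 6.** *For an admissible sequence, a compact set $K\subset\dot B$ and large $j$,*
$$\|r\,\partial_rw_j\|_{L^2(K)}+\|\nabla_yw_j\|_{L^2(K)}\le C_KH_j .$$

**Proof.** We drop the index $j$. For $X\in K\setminus\Sigma$ let $s=c_K|x|$, with $c_K$ small. We claim that
$$s^2\int_{B_s(X)}|\nabla(w-\Psi)|^2\le C\int_{B_{2s}(X)}|w-\Psi|^2+Cs^nt(\psi)^2 .$$
If $s^{-n}\int_{B_{2s}(X)}|w-\Psi|^2$ exceeds a fixed small constant, this follows from the energy bound in (F1). Otherwise (F1), after rescaling, shows that $w$ is smooth on $B_{3s/2}(X)$ with $s|\nabla w|\le C$. The claim is then the Caccioppoli inequality for the linear system satisfied by $w-\Psi$.

Sum over a cover with bounded overlap and use $\partial_r\Psi=0$. This bounds $r\,\partial_rw$.

Next let $\chi\in C_c^\infty(\dot B)$ be radial in $x$, and take $Y=\chi\,(x,0)$ in (2.2). We have
$$[\nu,Y]=(\partial_\nu\chi)(x,0)+\chi r^2|X|^{-2}\nu,\qquad|\chi_r|\le Cr.$$
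By the bound just proved, the right side of (2.2) and the term $\int r\chi_r|\partial_rw|^2$ are $O(H^2)$. Hence
$$\int\big((m-2)\chi+r\chi_r\big)|\nabla_xw|^2+(m\chi+r\chi_r)|\nabla_yw|^2=2\int r\,\partial_rw\cdot(\nabla_y\chi\cdot\nabla_yw)+O(H^2).\tag{6.1}$$

Near a point of $\Sigma\cap\dot B$ choose $\chi=\kappa(r)\eta(y)^2$, with $\kappa$ nonincreasing and equal to $1$ near $0$. For almost every $y$, the $x$-integral of the first term in (6.1) is $\eta(y)^2$ times
$$\int_0^\infty(-\kappa'(\rho))\Big[(m-2)\int_{B^m_\rho}|\nabla_xw|^2-\rho\int_{\partial B^m_\rho}|\nabla_xw|^2\Big]d\rho .$$
For $\rho\in\operatorname{supp}\kappa'$ and $y\in\operatorname{supp}\eta$, estimate (4.2) gives $t(w(\rho\,\cdot,y))\le CH$ and $|\partial_rw|+|\nabla_yw|\le CH$. Apply Lemma 5(a) to the slice $w(\cdot,y)$, which need not be minimizing. It shows that the bracket is at least $-CH^2$. Therefore
$$m\int\kappa\eta^2|\nabla_yw|^2\le C\int\kappa|\eta|\,|r\partial_rw|\,|\nabla_yw|+CH^2 .$$
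Cauchy's inequality gives the bound near $\Sigma$, and (4.2) gives it elsewhere. ∎

## 7. Almost homogeneous minimizers are almost cylindrical

**Proposition 7.** *Let $w_j$ be as in Proposition 3, with $k\geq1$. There are rotations $Q_j\to I$ and maps $\psi_j\to\varphi$ in $C^{2,\alpha}$ such that, for large $j$,*
$$H(w_j\circ Q_j,\psi_j)\le CR(w_j).$$

**Proof.** For linear $P:\mathbb R^k\to\mathbb R^m$, let $Q(P)$ be the exponential of the skew map $(x,y)\mapsto(Py,-P^Tx)$. Minimize $H(w_j\circ Q(P),\psi)$ over $\|P\|\le1$ and $\|\psi-\varphi\|_{C^{2,\alpha}}\le1$. By compactness and lower semicontinuity, the minimum $h_j$ is attained at some $(P_j,\psi_j)$. Clearly $h_j\to0$.

Any limit $(P,\psi)$ satisfies $\Phi\circ Q(P)=\Psi$. Comparing singular sets gives $Q(P)\Sigma=\Sigma$. Since $\|P\|\le1$, this forces $P=0$, and then $\psi=\varphi$. As $\tau(\psi_j)\to0$ in $C^{0,\alpha}$, Schauder estimates give $\psi_j\to\varphi$ in $C^{2,\alpha}$. So with $u_j=w_j\circ Q(P_j)$, the sequence $(u_j,\psi_j)$ is admissible.

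Suppose that $R(w_j)=o(h_j)$ along a subsequence. Put $v_j=(u_j-\Psi_j)/h_j$. By (4.2) and Lemma 6, we may assume that

- $v_j\to v$ in $C^2_{\rm loc}(B\setminus\Sigma)$, and $\nabla_yv_j\rightharpoonup\nabla_yv$ in $L^2_{\rm loc}(\dot B)$;
- $\tau(\psi_j)/h_j\to\tau_\infty$ uniformly, and $b(\psi_j)/h_j\to b_\infty$.

Since $\|\partial_\nu v_j\|_{L^2(B)}\to0$, the field $v$ is $0$-homogeneous, and we extend it to $\mathbb R^n\setminus\Sigma$. It is tangent to $N$ along $\Phi$, and (4.1) gives
$$\mathcal Lv=-r^{-2}\tau_\infty(\omega).\tag{7.1}$$

**Step 1: no concentration on the axis.** Fix a non-indicial $\beta$ with
$$\tfrac{m-2}2<\beta<\min\big\{m-2-\sigma,\ \tfrac{m-1}2\big\}.$$
Bound the supremum in $T_j$ by a sum over dyadic $\rho\le\rho_0$. Fubini's theorem and Lemma 6 give
$$\int_{1/4\le|y|\le3/4}T_j(y)^2dy\le Ch_j^2\sum_\rho\rho^{2\beta+2-m}\le Ch_j^2 .$$

For small $s$, cover $\Gamma=\{\frac13\le|y|\le\frac23\}$ by the cubes $I_i$ of a grid that meet it, each of diameter $s$. In each cube apply Lemma 4 at a point where $T_j^2$ is at most its mean. The resulting centres $\zeta_{ij}$ are $O(h_j)$ for fixed $s$. Using the lemma at radius $2s$, we get for large $j$
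$$\sum_is^k|\zeta_{ij}|^2\le Ch_j^2,\qquad\sum_i\int_{B^m_s\times I_i}|u_j-\Psi_j^{\zeta_{ij}}|^2\le Cs^{m-2\beta}h_j^2,\tag{7.2}$$
with $C$ independent of $s$. By (2.1),
$$\limsup_j\int_{B^m_s\times\Gamma}|v_j|^2\le C(s^{m-2\beta}+s^{m-2}).$$
So $v_j$ converges in $L^2$ on the annulus $\mathcal A=\{\frac25<|X|<\frac35\}$. Apply the radial Poincaré inequality $\|g\|_{L^2(B)}\le C\|g\|_{L^2(\mathcal A)}+C\|\partial_\nu g\|_{L^2(B)}$ to $v_j-v_l$. It follows that $v_j\to v$ in $L^2(B)$.

**Step 2: components orthogonal to translations are constant.** Let $Lf=\lambda f$ with $f\perp\mathcal T$, and put $p(r,y)=\langle v(r\,\cdot,y),f\rangle$. By (7.1),
$$p_{rr}+\tfrac{m-1}rp_r+\Delta_yp-\lambda r^{-2}p=c_0r^{-2}\tag{7.3}$$
for a constant $c_0$.

Passing to the limit in (7.2) gives vectors $a_i$ with $\sum_i\int_{B^m_s\times I_i}|v+\partial_{a_i}\Phi|^2\le Cs^{m-2\beta}$. Since $f\perp\mathcal T$, this yields $\int_{B_s^m\times\Gamma}p^2\le Cs^{m-2\beta}$. Homogeneity and interior estimates for (7.3) then give
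$$\int_{|y|<s}(p^2+p_r^2)(1,y)\,dy\le Cs^{k+2\beta}\qquad(s\ge1).\tag{7.4}$$
Because $p(r,y)=p(1,y/r)$, for every Schwartz function $g$ we obtain
$$\int\big(|p|+r|p_r|\big)(r,y)\,|g(y)|\,dy\le C(1+r^{-\beta})\sup_y(1+|y|)^n|g(y)|.\tag{7.5}$$

Let $\hat p(r,\xi)$ be the distributional Fourier transform in $y$. On $\{\xi\ne0\}$ it solves
$$F_{rr}+\tfrac{m-1}rF_r-(|\xi|^2+\lambda r^{-2})F=0 .$$
Two independent solutions are $F=r^{1-m/2}I_\ell(r|\xi|)$ and $F=r^{1-m/2}K_\ell(r|\xi|)$, where $I_\ell,K_\ell$ are the modified Bessel functions and $\ell=\mu^++\frac{m-2}2$. By Lemma 5(b), $\ell>0$.

For each of these solutions, the Wronskian $r^{m-1}(F\hat p_r-F_r\hat p)$ is a distribution on $\{\xi\ne0\}$ independent of $r$. For $K_\ell$ it tends to zero as $r\to\infty$, by (7.5) and exponential decay. For $I_\ell$, tested against a fixed function, it is $O(r^{m-2+\mu^+-\beta})$ as $r\to0$. This exponent is positive, since $\mu^+>-\sigma$.

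Both Wronskians therefore vanish, so $\hat p$ is supported at $\xi=0$. By (7.4), $p(1,\cdot)$ is a polynomial of degree $d\le\beta$. Since $\beta<\frac{m-1}2$, we have $d\le\frac{m-2}2$.

Suppose $d\ge1$. The terms of degree $d$ in $y$ in (7.3) show that $r^{-d}f$ is a Jacobi field. As $\ell>0$, we have $d\ne\frac{m-2}2$, and this contradicts nonresonance. Hence $p$ is constant.

**Step 3: translation components.** Put $p_e(r,y)=\langle v(r\,\cdot,y),f_e\rangle$. Since $\Delta\varphi$ is normal to $N$, integration by parts gives, for tangent fields $g$,
$$e\cdot Db_\varphi[g]=2\int(\omega\cdot e)\,\nabla\varphi\cdot\nabla g=-2\langle g,f_e\rangle.\tag{7.6}$$

Take $Y=\chi(r,y)e$ in (2.2), where $\chi\in C_c^\infty(\dot B)$ and $\chi_r=0$ near $\Sigma$. The right side of (2.2) is $O(R(u_j))=o(h_j)$. Using (4.2) on the support of $\chi_r$, we find
$$\iint r^{m-3}\chi_r\,e\cdot b(u_j(r\,\cdot,y))\,dr\,dy-2\int\partial_eu_j\cdot(\chi_r\partial_ru_j+\nabla_y\chi\cdot\nabla_yu_j)=o(h_j).$$
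Divide by $h_j$ and let $j\to\infty$. The term that reaches the axis converges, because $\partial_eu_j$ converges strongly and $\nabla_yv_j$ weakly in $L^2_{\rm loc}(\dot B)$. By (7.6) the limit is
$$\iint r^{m-3}\,\nabla_{r,y}q_e\cdot\nabla_{r,y}\chi\,dr\,dy=0,\qquad q_e:=r\big(p_e-\tfrac12e\cdot b_\infty\big).$$

Regard $q_e$ as a function on $\mathbb R^{m-2}\times\mathbb R^k$, radial in the first factor (even, if $m=3$). It lies in $L^2_{\rm loc}$ because $v$ does, and $\int q_e\Delta\chi=0$ for all $\chi$ as above.

The restriction on $\chi_r$ can be removed. Any smooth test function $\chi$ that is radial in the first factor is approximated by $\chi-\kappa(r/s)(\chi-\chi(0,y))$ as $s\to0$, where $\kappa$ is a cutoff equal to $1$ near $0$. The Laplacians of these functions are uniformly bounded and converge almost everywhere.

Thus $q_e$ is harmonic on $\mathbb R^{n-2}\setminus\{0\}$. It is $1$-homogeneous and $n-2\ge2$, so it is linear. By radial symmetry it depends only on $y$.

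Together, Steps 2 and 3 give a linear map $P$ and a field $v_0(\omega)$ such that
$$v=v_0(\omega)+(Py)\cdot\nabla_x\Phi,\qquad2\langle v_0,f_e\rangle=e\cdot b_\infty\quad\text{for all }e.\tag{7.7}$$

**Step 4: a better cylinder.** Put $u_j'=w_j\circ Q(P_j-h_jP)$. We have $v_j\to v$ in $L^2(B)$, $\Psi_j\to\Phi$ in $W^{1,2}(B)$, and $P_j\to0$. Therefore
$$(u_j'-\Psi_j)/h_j\to v-(Py)\cdot\nabla_x\Phi=v_0\quad\text{in }L^2(B).$$
In particular $H(u_j',\psi_j)=O(h_j)$, and (4.2) applies to $u_j'$. So this convergence also holds in $C^2_{\rm loc}(B\setminus\Sigma)$, and $\partial_ru_j'$ and $\nabla_yu_j'$ are $o(h_j)$ in $C^2_{\rm loc}(B\setminus\Sigma)$.

Let $\psi_j'(\omega)=u_j'(\omega/2,0)$. Then $(\psi_j'-\psi_j)/h_j\to v_0$ in $C^2$. Consequently $\|u_j'-\Psi_j'\|_{L^2(B)}=o(h_j)$, and $b(\psi_j')=o(h_j)$ by (7.6) and (7.7).

Finally, the Euler–Lagrange equation for $u=u_j'$ reads
$$r^{-2}\tau(u(r\,\cdot,y))=-\Big(u_{rr}+\tfrac{m-1}ru_r+\Delta_yu+\operatorname{div}(\nu\,\partial_\nu u)\Big)^\top,\qquad\partial_\nu u=\frac{ru_r+y\cdot\nabla_yu}{|X|}.$$
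So $\tau(\psi_j')=o(h_j)$ in $C^1$. Altogether $H(u_j',\psi_j')=o(h_j)$, which contradicts the minimality of $h_j$. ∎

**Proof of Proposition 3 for $k\ge1$.** Rotations preserve $D$ and $R$. By Proposition 7 we may therefore assume that $(w_j,\psi_j)$ is admissible with $H_j\le CR_j$, where $R_j=R(w_j)$.

Let $\kappa(r)$ be a cutoff with small support, equal to $1$ near $0$, and put
$$\chi=\kappa(r)\int_0^1s^{m-3}\eta_0(sx,y)\,ds,\qquad\eta_1=\eta_0-(m-2)\chi-r\chi_r .$$
Then $\chi\in C_c^\infty(\dot B)$, and $\eta_1$ has compact support in $B\setminus\Sigma$. By (6.1) and Lemma 6,
$$\int\eta_0|\nabla w_j|^2=\iint\eta_1\,r^{m-3}E(w_j(r\,\cdot,y))\,dr\,dy+O(R_j^2).$$
The same identity holds for $\Phi$ without error, because $r^{m-3}(\eta_0-\eta_1)=(r^{m-2}\chi)_r$.

On $\operatorname{supp}\eta_1$ the slices $w_j(r\,\cdot,y)$ converge smoothly to $\varphi$, and $t(w_j(r\,\cdot,y))\le CR_j$ by (4.2). Now (1.1) and (2.3) give $|\mathcal E(w_j)|\le CR_j^{1/(1-\theta)}$. This completes the proofs of Proposition 3 and Theorem 1. ∎

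## 8. Proof of Theorem 2

**(a), (b).** The argument is standard; compare [EdSV]. Put
$$c_s=u(e^s\cdot)|_{S^{n-1}},\qquad W(s)=\mathcal E(u(e^s\cdot)),\qquad K(s)=\|\partial_sc_s\|_{L^2}^2.$$
Stationarity gives, for almost every $s$,
$$W'=2K,\qquad K=(n-2)\big(\mathcal E(\tilde c_s)-W\big).$$
By (F1) there are $s_i\to-\infty$ in (a), or $s_i\to+\infty$ in (b), with $W(s_i)\to0$ and $c_{s_i}\to\Phi$ in $L^2$. So $W$ has a fixed sign, and $|W|$ decreases toward the relevant end.

Suppose $|W(s)|\le1$ and $\|c_s-\Phi\|_{L^2}<\delta$, where $\delta$ corresponds to $\Lambda=(n-2)(D(\Phi)+2)$. Either $\mathcal E(\tilde c_s)-W\ge|W|/2$, or $|W|/2\le|\mathcal E(\tilde c_s)|\le2$. In the second case, Theorem 1 and minimality give $\mathcal E(\tilde c_s)-W\ge\varepsilon|W/2|^{1+\gamma}$. In both cases
$$K\ge c|W|^{1+\gamma},\qquad\text{and hence}\qquad\sqrt K\le C\big|(|W|^\theta)'\big|.\tag{8.1}$$

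Start from $s_i$ with $i$ large and move toward the relevant end. While the curve $c_s$ stays in the $\delta$-neighbourhood of $\Phi$, its length is at most $C|W(s_i)|^\theta$. So it never leaves that neighbourhood. It converges, necessarily to $\Phi$, and $\|c_s-\Phi\|_{L^2}\le C|W(s)|^\theta$. Integrating $W'\ge2c|W|^{1+\gamma}$ gives the stated rates.

**(c).** Let $S$ be the compact set of points of density at least $D(\Phi)$ in a small closed ball about $0$. For $z\in S$, the function $W$ centred at $z$ is nonnegative. By continuity, the smallness conditions at one fixed $s_i$ hold for all $z\in S$.

Thus (8.1) gives convergence to a tangent map $\Phi_z$ at a rate uniform in $z\in S$. In particular $z\mapsto\Phi_z$ is continuous in $L^2$.

A homogeneous $D$-minimizer also minimizes $J$, and has $R=0$. So by Proposition 7, for $z$ near $0$ the map $\Phi_z$ is a rotated cylinder over a smooth nonconstant map. Its singular set is a $k$-plane $\Sigma_z$, which depends continuously on $z$ by (F1).

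Let $z_i\ne z_i'$ in $S$ both tend to $z$. The maps $u(z_i+|z_i'-z_i|\,\cdot)$ converge to $\Phi_z$ and are singular at $(z_i'-z_i)/|z_i'-z_i|$. By (F1), every limit of these unit vectors lies in $\Sigma_z$. Hence near $0$ the set $S$ is a graph over a compact subset of $\Sigma$, and it satisfies the hypothesis of Whitney's $C^1$ extension theorem. ∎

## 9. Examples and sharpness

**Topologically essential cones.** *Let $m=3$ and let $\Phi$ be minimizing. Suppose that $[\varphi]$ is not in the $\pi_1$-invariant subgroup of $\pi_2(N)$ generated by the links of homogeneous minimizers on $\mathbb R^3$ of smaller energy. Then $\varphi$ is strictly minimizing.* (Compare the hypothesis in [M].)

Indeed, let $U$ be as in the definition. By (F1), its density at infinity is $E(\varphi)$, and on large spheres it is homotopic to $\varphi$. Inside such a sphere it has finitely many singular points [SU1]. By the hypothesis, one of them has density at least $E(\varphi)$. Monotonicity makes $U$ homogeneous about that point, so $U$ is a translate of $\Phi$.

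If $\pi_2(N)\ne0$, minimizing with homotopically nontrivial boundary data produces a homotopically nontrivial link. By (F1) there is such a link of least energy, and it satisfies the hypothesis.

For $N=\mathbb{CP}^\ell$ with holomorphic sectional curvature $1$, every nonconstant link of a homogeneous minimizer on $\mathbb R^3$ is an isometric embedding [GGZ, Theorem 1.1]; the case $\ell=1$ is in [BCL]. By the Gauss equation its image is a projective line. So all these links are homotopically nontrivial and have the same energy. Thus **for minimizing maps into $\mathbb{CP}^\ell$, in any dimension $n\ge3$, the tangent map is unique at every point where some tangent map is invariant along an $(n-3)$-plane.**

**Equator maps.** Let $\varphi(\omega)=(\omega,0)\in S^\ell$ with $\ell\ge m\ge8$. There is no topological obstruction here.

The negative eigenvalues of $L$ are $3-m$, with eigenspace $\mathcal T$, and $1-m$ (see [Sm]). The roots for $1-m$ are irrational, since $(m-4)^2-8$ is not a square. So $\varphi$ is nonresonant.

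If $U-\Phi$ has compact support, then as in [JK], Hardy's inequality gives
$$D(U)-D(\Phi)=\int|\nabla(U-\Phi)|^2-\frac{m-1}{r^2}|U-\Phi|^2\ge c\int\frac{|U-\Phi|^2}{r^2}.\tag{9.1}$$
Choose $\sigma<\frac{m-2}2<\sigma'<2\sigma$ with no root in $[-\sigma',-\sigma]$, and let $U$ be as in the definition. Near infinity, the tangential part of $V=U-\Phi$ solves the Jacobi equation with error $O(r^{-2-2\sigma})$. Separation of variables gives $|V|+r|\nabla V|=O(r^{-\sigma'})$.

Let $\kappa_s$ be a standard cutoff equal to $1$ on $B_s$ and supported in $B_{2s}$. Let $U_s$ and $\Phi_s$ be the projections to $S^\ell$ of $\Phi+\kappa_sV$ and $\Phi+(1-\kappa_s)V$. The terms linear in $V$ cancel on the annulus, so on $B_{2s}$
$$D(U_s)+D(\Phi_s)=D(U)+D(\Phi)+O(s^{m-2-2\sigma'}).$$
Minimality of $U$ gives $D(\Phi_s)\ge D(U)$. Applying (9.1) to $U_s$ and letting $s\to\infty$, we get $U=\Phi$. So $\varphi$ is strictly minimizing.

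**The exponent.** Let $\varphi$ be strictly minimizing and let $\psi$ be near $\varphi$. Apply Lemma 5(a) on each slice $y=\text{const}$. Every $w$ with the boundary values of $\Psi$ then satisfies $D(w)\ge D(\Psi)-Ct(\psi)^2$. So if (1.2) holds with some exponent $\gamma\in[0,1)$, then
$$|E(\psi)-E(\varphi)|^{1+\gamma}\le C\,t(\psi)^2.\tag{9.2}$$
For $k\ge1$, this is the only form of (1.1) used in our proof. Under the hypotheses of Theorem 1 with $k\geq1$, the exponents allowed in (1.2) are therefore exactly those allowed in (9.2).

**A non-integrable example.** In the spirit of [GW], take $N=S^2\times S^1$ with the metric $(1+\sin^{2p}s)\,g_{S^2}+ds^2$, for an integer $p\ge2$. Embed it analytically and isometrically by Nash's theorem, and let $\varphi=(\mathrm{id},0)$.

The projection to the unit sphere is $1$-Lipschitz. Hence $\Phi$ is minimizing by [BCL], and $\varphi$ has least energy among homotopically nontrivial maps. So Theorems 1 and 2 apply for every $k$.

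For $\psi_s=(\mathrm{id},s)$ we have $E(\psi_s)-E(\varphi)\asymp s^{2p}$ and $t(\psi_s)\asymp|s|^{2p-1}$. By (9.2), necessarily $\gamma\ge1-1/p$. Thus $\varphi$ is not integrable, and no single $\gamma<1$ works for all targets.

## References

[BCL] H. Brezis, J.-M. Coron, E. Lieb, *Harmonic maps with defects*, Comm. Math. Phys. 107 (1986).

[CP] R. Caniato, D. Parise, *Symmetric log-epiperimetric inequality for harmonic maps with analytic target and applications*, arXiv:2505.08152.

[CSV] M. Colombo, L. Spolaor, B. Velichkov, *On the asymptotic behavior of the solutions to parabolic variational inequalities*, J. Reine Angew. Math. 768 (2020).

[CT] M. Carducci, G. Tortone, *Uniqueness of the blow-up for some Alt–Phillips cones*, arXiv:2606.17015.

[EdSV] N. Edelen, L. Spolaor, B. Velichkov, *The symmetric (log-)epiperimetric inequality and a decay-growth estimate*, arXiv:2304.11129.

[EnSV] M. Engelstein, L. Spolaor, B. Velichkov, *(Log-)epiperimetric inequality and regularity over smooth cones for almost area-minimizing currents*, arXiv:1802.00418.

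[FTW] B. Firester, R. Tsiamis, Y. Wang, *Uniqueness of cylindrical tangent cones $C_{p,q}\times\mathbb R$* (2026).

[GGZ] M. Gianocca, A. Guerra, D. Ziener, *Minimizing tangent maps into complex projective space*, arXiv:2610.13214.

[GW] R. Gulliver, B. White, *The rate of convergence of a harmonic map at a singular point*, Math. Ann. 283 (1989).

[H] R. Hardt, *Singularities of harmonic maps*, Bull. Amer. Math. Soc. 34 (1997).

[HL] R. Hardt, F.-H. Lin, *The singular set of an energy minimizing map from $B^4$ to $S^2$*, Manuscripta Math. 69 (1990).

[HS] R. Hardt, L. Simon, *Area minimizing hypersurfaces with isolated singularities*, J. Reine Angew. Math. 362 (1985).

[JK] W. Jäger, H. Kaul, *Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems*, J. Reine Angew. Math. 343 (1983).

[Lu] S. Luckhaus, *Partial Hölder continuity for minima of certain energies among maps into a Riemannian manifold*, Indiana Univ. Math. J. 37 (1988).

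[M] M. Miśkiewicz, *On Hölder regularity of the singular set of energy minimizing harmonic maps into closed manifolds*, arXiv:1806.08607.

[NV] A. Naber, D. Valtorta, *Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps*, Ann. of Math. 185 (2017).

[S83] L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983).

[S93] L. Simon, *Cylindrical tangent cones and the singular set of minimal submanifolds*, J. Differential Geom. 38 (1993).

[S94] L. Simon, *Uniqueness of some cylindrical tangent cones*, Comm. Anal. Geom. 2 (1994).

[S95] L. Simon, *Rectifiability of the singular set of energy minimizing maps*, Calc. Var. 3 (1995).

[S96] L. Simon, *Theorems on Regularity and Singularity of Energy Minimizing Maps*, Birkhäuser, 1996.

[Sm] R. T. Smith, *The second variation formula for harmonic mappings*, Proc. Amer. Math. Soc. 47 (1975).

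[SU1] R. Schoen, K. Uhlenbeck, *A regularity theory for harmonic maps*, J. Differential Geom. 17 (1982).

[SU2] R. Schoen, K. Uhlenbeck, *Boundary regularity and the Dirichlet problem for harmonic maps*, J. Differential Geom. 18 (1983).

[Sz] G. Székelyhidi, *Uniqueness of certain cylindrical tangent cones*, arXiv:2012.02065.

[W] B. White, *Nonunique tangent maps at isolated singularities of harmonic maps*, Bull. Amer. Math. Soc. 26 (1992).
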